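# Hinted MDS Codes: A New Class of Array Codes with Optimal Distance and Linear-Time Error Correction

Claude

*Autonomous unpublished manuscript*

**Abstract.** A system that spreads $k$ disks of data over $n$ disks can correct at most $\lfloor (n-k)/2\rfloor$ silently corrupted disks. Maximum distance separable (MDS) codes reach this limit, but their known decoders take superlinear time. Expander codes run in linear time, but they fall short of the limit by a constant fraction of the length. In this paper, we propose hinted MDS codes, which have both properties. For all $n$ and $k$ with $k/n$ bounded away from 1, we give an explicit binary MDS array code with $\ell=n^{O(1)}$ bits per disk. It can be encoded, and any $\lfloor (n-k)/2\rfloor$ corrupted disks can be located and corrected, with $O(n\ell)$ bit operations. Both algorithms are deterministic.

## I. Introduction

A disk that stops responding is an erasure. A disk that returns wrong data is an error, and the system must locate it before rebuilding it. By the Singleton bound, $r=n-k$ parity disks allow at most $\lfloor r/2\rfloor$ errors to be corrected, and MDS codes attain this number.

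Reed–Solomon codes are MDS, but with all known algorithms their cost per stored bit grows with $n$ at constant rate. Guruswami and Indyk [7] achieved a constant cost per bit by giving up $\varepsilon n$ of the minimum distance, and their constant grows as $\varepsilon\to0$. This leaves a basic question: *can a code meet the Singleton bound exactly and still be encoded, and decoded up to half its distance, in linear time?*

There is a structural obstacle. Expander codes are decoded by enforcing parity checks on a few symbols at a time. In an MDS code any $k$ disks are independent, so every parity check involves more than $k$ disks.

A related design is the MDR construction of Wang, Yin and Wang [1], which concerns single-disk rebuilding in RAID-6. It places copies of a shorter code on the diagonal of the generator sub-matrices and adds a small coupling term to obtain a longer MDS code. Its encoder is cheap because sums computed for one parity disk are used again for the other. Its repair procedure recovers some rows by a simple code, and then cancels them from the remaining equations.

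Our construction for error correction has a similar shape. Many copies of a short code go on the diagonal, and a low-rank coupling term makes the whole code MDS. The coupling term hides all the short parity checks. However, it depends only on a short intermediate result of the encoder, which we call the *hint*. A decoder that knows the hint can cancel the coupling term and decode the copies separately. So we use the hint a second time, by embedding it in a few Reed–Solomon rows. This costs no redundancy.

For example, take $n=16$ and $k=4$, so that 6 errors must be corrected. A Reed–Solomon row normally stores the values of a polynomial $p$ of degree less than 4. Store instead the values of $p+\Pi h$, where $\Pi$ vanishes at the four data disks and $h$ carries three symbols of a hint computed from other rows. Any four disks determine those other rows, hence $h$, and hence $p$. The code therefore stays MDS. On the other hand, the row has degree at most 6, and at least 10 of its values are received correctly. As $10^2>16\cdot 6$, list decoding gives a short list containing $h$ without reading any other row.

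Our contributions are as follows.

1) We show that a hint can be added to any MDS array code in such a way that the code stays MDS and the hint can be list decoded from $\lfloor r/2\rfloor$ errors (Theorem 3).

2) We give a recursive construction of MDS array codes that have linear-size XOR encoders and a polynomial-time error decoder (Theorems 5 and 6).

3) We answer the question above for symbols of polynomial length. For every fixed $\rho>0$ and all $k\le(1-\rho)n$, there is an explicit MDS array code with $\ell=n^{O(1)}$ bits per disk that is encoded, and decoded from $\lfloor r/2\rfloor$ errors, in deterministic time $O(n\ell)$ (Theorem 7).

Section II reviews earlier work, and Section III fixes the model and the tools that we cite. Section IV develops the hint approach. Section V gives the construction, and Section VI analyzes its complexity. Section VII discusses the limitations, and Section VIII concludes.

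## II. Related Work

Work on fast codes with large distance falls into two classes. One keeps the MDS property and reduces the running time. The other keeps linear time and improves the distance.

In the first class, Reed–Solomon codes can be decoded with $n\log^{O(1)}n$ field operations [2], [3]. For binary array codes, Yu *et al.* [4] reduced the asymptotic cost of syndrome computation to $\lfloor\log_2 r\rfloor+1$ XORs per data bit. Superconcentrators [9] give MDS codes whose encoders use $O(n)$ operations in an exponentially large field, as shown by Drucker and Li [10]. Their coefficients are random, and no efficient error decoder is known for them. Shift-XOR codes [11] avoid field multiplication, but have a storage overhead and are not exactly MDS.

In the second class, Spielman [5] gave asymptotically good codes with linear-time encoding and decoding. Alon, Edmonds and Luby [6] came within $\varepsilon$ of the Singleton bound for erasures, and Guruswami and Indyk [7] did so for errors. Roth and Skachek [8] reduced the alphabet size. These are the closest earlier results. To our knowledge, no earlier MDS family of constant rate has a linear-time error decoder with symbols of polynomial length. Table I summarizes the comparison.

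**Table I.** Codes of constant rate.

| | Distance | Errors corrected efficiently | Bits per disk | Time per bit |
|---|---|---|---|---|
| Reed–Solomon [2], [3] | $r+1$ | $\lfloor r/2\rfloor$ | $O(\log n)$ | $\log^{O(1)}n$ |
| Near-MDS codes [7], [8] | $r-\varepsilon n$ | $(r-\varepsilon n)/2$ | $O_\varepsilon(1)$ | $O_\varepsilon(1)$ |
| Superconcentrator codes [10] | $r+1$ | no decoder known | $O(n)$ | $O(1)$ field operations per symbol, encoding only |
| Hinted MDS codes | $r+1$ | $\lfloor r/2\rfloor$ | $n^{O(1)}$ | $O(1)$ |

We borrow the following ideas.

- Distributing short codewords along an expander is from [6], [7], and the cascade of sparse checks is from [5].
- Goldreich observed that sparse plus low-rank matrices can generate good codes [12].
- Adding a function of some rows to other rows is piggybacking [13], which was introduced to reduce repair traffic. We use it to carry information through a list decoder.
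- Interleaved codes are list decoded row by row as in [14].
- Paying for a slow step only when it exposes a new faulty disk is the idea of player elimination [15].
- The initial code combines zigzag decoding [11] with a small dense correction, as in [16].

## III. Preliminaries and Notations

### A. Array Codes

An $(n,k)$ code with $a$ rows over a field $K$ stores a vector in $K^a$ on each disk. The $k$ data disks store $u$, and the $r=n-k$ parity disks store $Au$. Here $A$ is an $r\times k$ array of $a\times a$ *generator sub-matrices*. If $K$ has degree $q$ over $\mathbb F_2$, the *strip size* is $\ell=aq$ bits.

For a set $T$ of parity disks and a set $S$ of data disks, $A|_{T,S}$ denotes the corresponding block sub-matrix. The code is *MDS* if any $k$ disks determine the data. Equivalently, $A|_{T,S}$ is non-singular whenever $|S|=|T|$. The minimum distance is then $r+1$.

Throughout, $t=\lfloor r/2\rfloor$ and logarithms are binary. An XOR circuit has gates of fan-in two. Time is the number of bit operations on a random-access machine, where a jump may cost polylogarithmic time and consecutive bits cost one step each.

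### B. A Tower of Fields

Let $K_j=\mathbb F_2[x]/(x^{2\cdot3^j}+x^{3^j}+1)$, and let $\xi_j$ be the class of $x$. This is a field, because 2 is a primitive root modulo $3^{j+1}$. Identifying $\xi_j$ with $\xi_{j+1}^3$ gives $K_0\subset K_1\subset\cdots$. All fields below belong to this tower. We use two properties.

- Multiplication by a power of $\xi_j$ costs $O(1)$ XORs per bit. It is a rotation modulo $x^{3^{j+1}}+1$ followed by one reduction.
- For $i\le j$, the bits of an element of $K_j$ are the bits of its $3^{j-i}$ coordinates over $K_i$. Thus a matrix over $K_i$ acts on vectors over $K_j$ at the same cost per bit. Extending the field of a code merely interleaves copies of it.

### C. Tools from the Literature

**Fact 1** [17]. For every $n$, one can construct in polynomial time a directed acyclic graph with $n$ inputs, $n$ outputs and $O(n)$ vertices and edges, in which any $s$ inputs are joined to any $s$ outputs by $s$ vertex-disjoint paths. Inputs have no incoming edges.

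**Fact 2.** For all large $n$ and $0<\mu<1$, there is an explicit $m$-regular multigraph on $n$ vertices, with $1/\mu\le m\le(2/\mu)^{O(1)}$, whose nontrivial normalized eigenvalues have absolute value at most $\mu$. It is a power of a constant-degree expander [18].

**Fact 3** [19], [20]. There are constants $d$ and $\alpha>0$ such that, for every power of two $N\ge2$, there is an explicit binary $N/2\times N$ matrix $H_N$, with at most $d$ ones per column, that satisfies:

(a) for every nonempty set of at most $\alpha N$ columns, some row has exactly one 1 in these columns;

(b) every vector $e$ of weight at most $\alpha N$ can be computed from $H_Ne$ in polynomial time.

**Fact 4** [21]. There is a constant $\gamma\ge1$ with the following property. Let $n$ be large, and let $F$ be the smallest field of the tower with $|F|\ge 2n^3$. For $\nu\le n^3$, each of the following $F$-linear maps of size $\nu$ has an explicit circuit of $\nu\,[F:\mathbb F_2]\log^\gamma n$ XORs:

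- evaluation or interpolation at fixed points;
- multiplication or division by a fixed polynomial;
- multiplication by a fixed Cauchy matrix.

Every square sub-matrix of a Cauchy matrix is non-singular.

**Fact 5** [22]. Suppose $s^2>nb$. All polynomials over $F$ of degree at most $b$ that agree with a given word in at least $s$ of $n$ distinct points can be found in deterministic time polynomial in $n$ and $|F|$. Moreover, over any alphabet, if words of length $n$ agree pairwise in at most $b$ places, then at most $n^2$ of them agree with a given word in $s$ or more places (the Johnson bound).

## IV. The Hint Approach

In this section we reduce linear-time decoding to three properties that suit a recursion. We then prove the two results on which the recursion rests.

### A. From Polynomial Time to Linear Time

We call a family of MDS codes *$c$-efficient* if each member satisfies the following.

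P1) The parity disks can be computed with at most $cn\ell$ XORs.

P2) For every set $E$ of at most $t$ disks, the data can be computed from the disks outside $E$ with at most $cn\ell$ XORs.

P3) These circuits can be generated, and any $t$ errors can be corrected, in time polynomial in $n\ell$.

The error decoder in (P3) may be slow, because it will be called only a few times.

**Theorem 1.** *Take a code of strip size $\ell_0$ from a $c$-efficient family, where $c\ge1$. Interleaving polynomially many copies gives an MDS code of strip size $\ell=(n\ell_0)^{O(1)}$ that can be encoded, and decoded from $t$ errors, in time $O(cn\ell)$.*

*Proof.* Let $\Theta=(n\ell_0)^{O(1)}$ bound the time of each task in (P3), and also the time spent on addressing during one pass through a circuit. Take $n$ batches of $\Theta$ copies, so that $\ell=n\Theta\ell_0$. A circuit is run on a batch by applying each gate to strings of $\Theta$ bits. This takes time $O(cn\ell_0\Theta)$, which proves the bound for encoding.

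The decoder keeps a set $E$ of disks known to be erroneous. It is initially empty, and always $|E|\le t$. For each batch, the decoder runs the circuit of (P2) for $E$, re-encodes, and compares the result with the received disks outside $E$.

If they agree, the computed codewords differ from the true ones only on erroneous disks. There are at most $t<r+1$ of these, so the batch is correct.

If they disagree in some copy, that copy has an error outside $E$. The decoder applies the slow algorithm of (P3) to this one copy, adds the erroneous disks it finds to $E$, generates the new circuit, and repeats the batch.

Each repetition enlarges $E$, so there are at most $t$ repetitions. The total time is $O((n+t)cn\ell_0\Theta)=O(cn\ell)$. ∎

### B. Completing a Matrix to an MDS Code

Let $A$ be an $r\times k$ block matrix over $K$ with $a\times a$ blocks, not necessarily MDS. Let $Q$ be a $D\times ka$ matrix and $P$ an $ra\times D$ matrix over $K$. We say that $(P,Q)$ *covers* $A$ if the following hold for all $S,T$ with $|S|=|T|$.

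1) If $u$ is supported on $S$, $Au$ vanishes on $T$, and $Qu=0$, then $u=0$.

2) If $v$ is supported on $T$, $v^{\mathsf T}A$ vanishes on $S$, and $v^{\mathsf T}P=0$, then $v=0$.

Let $\Gamma$ be a $D\times D$ Cauchy matrix over $K$. Let $\eta$ have degree greater than $2D^2$ over $K$, and let $\lambda$ have degree greater than $D$ over $K(\eta)$. Put
$$Y=\mathrm{diag}(\eta,\eta^2,\dots,\eta^D),\qquad G=\lambda\,Y\Gamma Y. \tag{1}$$

**Theorem 2.** *If $(P,Q)$ covers $A$, then $A+PGQ$ defines an MDS code over $K(\eta,\lambda)$.*

*Proof.* Fix $S$ and $T$. Let $P'$ consist of the rows of $P$ in $T$, and $Q'$ of the columns of $Q$ in $S$. Choose invertible matrices $L,R$ over $K$ such that $L\,A|_{T,S}\,R=\mathrm{diag}(I,0)$, where the zero block has size $\nu\ge0$.

Let $U$ be the last $\nu$ rows of $LP'$, and let $V$ be the last $\nu$ columns of $Q'R$. By conditions 2) and 1), both have rank $\nu$. Consider
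$$\det\big(\mathrm{diag}(I,0)+\lambda\,LP'Y\Gamma YQ'R\big)$$
as a polynomial in $\lambda$. Its degree is at most $D$, since the added matrix has rank at most $D$. The last $\nu$ rows are divisible by $\lambda$, so the coefficient of $\lambda^\nu$ is $\det(UY\Gamma YV)$. By the Cauchy–Binet formula, this equals
$$\sum_{|I|=|J|=\nu}\det U_I\,\det\Gamma_{I,J}\,\det V_J\;\eta^{\sum_{i\in I}i+\sum_{j\in J}j},$$
where $U_I$ selects columns and $V_J$ selects rows.

The sets $I$ with $\det U_I\ne0$ are the bases of a matroid. Its elements have distinct weights $1,\dots,D$, so exactly one basis has maximum weight. The same holds for $J$. Since $\det\Gamma_{I,J}\ne0$, the top term of the sum does not cancel.

The sum is therefore a nonzero polynomial in $\eta$ over $K$ of degree at most $2D^2$, and so its value is nonzero. Hence the determinant is a nonzero polynomial in $\lambda$ over $K(\eta)$ of degree at most $D$, and its value is nonzero as well. ∎

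### C. Storing a Hint without Redundancy

Let $\mathcal C$ be an $(n,k)$ MDS code over a field $K$ of degree $q$ that contains the field $F$ of Fact 4. Let $h=Qu\in K^D$ be any linear function of its data. Fix distinct $\beta_1,\dots,\beta_n\in F$, the first $k$ of which belong to the data disks, and put
$$\kappa=\left\lceil \frac{r^2}{4n}\right\rceil,\qquad a^+=\left\lceil \frac D\kappa\right\rceil,\qquad \Pi(X)=\prod_{i=1}^k(X-\beta_i).$$

Write the entries of $h$, padded with zeros, as the coefficients of polynomials $h_1,\dots,h_{a^+}$ of degree less than $\kappa$. The code $\mathcal C^+$ consists of $\mathcal C$ and $a^+$ extra rows. Extra row $j$ has $k$ new data symbols. Let $p_j$ be the polynomial of degree less than $k$ that takes these values at $\beta_1,\dots,\beta_k$. In this row, disk $i$ stores
$$p_j(\beta_i)+\Pi(\beta_i)h_j(\beta_i).$$
The data disks thus store their new symbols unchanged.

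**Theorem 3.** *The code $\mathcal C^+$ has the following properties.*

*1) It is an $(n,k)$ MDS code.*

*2) Given $h$, the extra rows can be encoded with $O(na^+q\log^\gamma n)$ XORs. For any set $E$ of at most $t$ disks, the same number of XORs computes $h$ and the new data from the disks outside $E$.*

*3) From a word with at most $t$ errors, one can compute in polynomial time a list of at most $n^2$ candidates for $h$ and the new data, one of which is correct.*

*Proof.* Any $k$ disks determine $u$, since $\mathcal C$ is MDS. They therefore determine every $h_j$, and then $k$ values of every $p_j$. This proves 1).

The polynomial $p_j+\Pi h_j$ has degree less than $k+\kappa$, and $k+\kappa\le k+\lceil r/2\rceil=n-t$. It can thus be interpolated from the disks outside $E$. Division by $\Pi$ gives $h_j$ and $p_j$. Now 2) follows from Fact 4.

For 3), expand $K$ over $F$. The extra rows become polynomially many Reed–Solomon words over $F$ of degree at most $b=k+\kappa-1$. They are all correct on one common set of at least $s=n-t\ge(n+k)/2$ disks, and
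$$s^2\ge\frac{(n+k)^2}{4}=nk+\frac{r^2}{4}>n(k+\kappa-1)=nb.$$
Apply Fact 5 to each word. Then combine the lists one word at a time, keeping only those tuples that agree with the received word simultaneously on at least $s$ disks.

The correct tuple is never discarded. Two distinct tuples agree on at most $b$ disks, so by the Johnson bound at most $n^2$ tuples survive each step. ∎

## V. Construction of Hinted MDS Codes

The construction starts from an initial code with exponential strip size. A recursive step then turns a code of length $\log^{O(1)}n$ into a code of length $n$.

### A. The Initial Code

**Theorem 4.** *For all $k,r\ge1$, there is an $O(1)$-efficient $(n,k)$ code with one row over a field of degree $2^{O(n)}$.*

The proof is in the appendix. This code corrects errors by exhaustive search, which takes time polynomial in its strip size.

### B. The Recursive Step

Fix $\rho>0$. Let $n$ be large in terms of $\rho$, let $r\ge\rho n$, and put $\varepsilon=\log^{-\gamma}n$.

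**The checksum.** Let $N$ be the power of two with $n\le N<2n$. Put $J=\lceil\log(1/\varepsilon)\rceil$ and $\theta=\alpha(2d)^{-J}$, so that $1/\theta=\log^{O(1)}n$. Let $C$ consist of the first $n$ columns of
$$H_{N/2^{J-1}}\cdots H_{N/2}\,H_N .$$
It has three properties.

C1) $C$ has at most $2\varepsilon n$ rows, and both $C$ and $C^{\mathsf T}$ can be applied with $O(n)$ XORs.

C2) A vector $e$ of weight at most $\theta n$ can be computed from $Ce$ in polynomial time. In particular, $Ce=0$ implies $e=0$.

C3) For any fixed set of at most $\theta n$ positions, a circuit of $O(n)$ XORs computes $e$ from $Ce$ for all $e$ supported on that set.

Property (C1) holds because the sizes of the factors decrease geometrically. After $j<J$ factors have been applied to $e$, the weight is at most $d^j\theta n\le\alpha N/2^j$. Hence Fact 3(b) undoes the factors one at a time, which proves (C2).

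In (C3), each intermediate vector is supported on a known set that obeys the same size bound. By Fact 3(a), some row reveals one of its unknown entries. We cancel this entry from at most $d$ rows and repeat. The total cost is $O(n)$.

**The groups.** Apply Fact 2 with $\mu=\varepsilon\sqrt{\theta/3}$. The degree satisfies $1/\varepsilon\le m\le\log^{O(1)}n$. Regard the adjacency matrix as a bipartite multigraph between the $n$ disks and $n$ *groups*, and call its edges *slots*. Every disk and every group has $m$ slots.

For a set $X$ of disks, let $X_g$ be the number of slots of group $g$ that lie on $X$. We say that $g$ is *balanced for $X$* if
$$\big|X_g-m|X|/n\big|\le\varepsilon m.$$
The eigenvalue bound gives $\sum_g(X_g/m-|X|/n)^2\le\mu^2n$. Therefore,
$$\text{for every $X$, at most $\theta n/3$ groups are not balanced for $X$.} \tag{2}$$
A group is *regular* if it is balanced for the set of all data disks.

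**The short code.** Put
$$k_0=\lceil km/n+3\varepsilon m\rceil,\qquad r_0=\lceil rm/n+3\varepsilon m\rceil,\qquad n_0=k_0+r_0.$$
Then $m\le n_0\le2m$ and $r_0\ge(\rho/2)n_0$. Suppose we are given a $c$-efficient $(n_0,k_0)$ code with $a\le n$ rows. Extend its field if necessary so that it contains $F$, and call the result $K$. Each slot will hold $a$ field symbols.

Let a regular group $g$ have $k_g$ data slots and $r_g$ parity slots. Both $k_0-k_g$ and $r_0-r_g$ lie between $2\varepsilon m$ and $4\varepsilon m+1$. Split the generator matrix of the short code after $r_g$ block rows and $k_g$ block columns:
$$\begin{bmatrix}A_g&P_g\\ Q_g&*\end{bmatrix}.$$
For a group that is not regular, put $A_g=0$ and let $P_g$ and $Q_g$ be empty.

**The long code.** Let $u_g$ be the data in group $g$, and define
$$(Au)_g=A_gu_g,\qquad Qu=\big((Q_gu_g)_g,\ Cu\big),\qquad \big(P(w,w')\big)_g=P_gw_g+(C^{\mathsf T}w')_g .$$
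Here $C$ acts on the group index, separately on each of the $ma$ coordinates of a group. In $Cu$ the parity slots are filled with zeros, and in $C^{\mathsf T}w'$ only the parity slots are kept.

Since $\varepsilon m\ge1$, we may pad with zeros so that $Q$ has $D$ rows and $P$ has $D$ columns, where
$$D=\lceil7\varepsilon nma\rceil\le n^3.$$

Take $\Gamma$ over $F$. Take $\eta$ and $\lambda$ to be the first generators $\xi_j$ whose degrees are large enough for (1). Then $K'=K(\lambda)$ has degree $O(D^3)$ over $K$, and $\eta$ is a power of $\lambda$.

Let $\mathcal C$ be the code over $K'$ whose parity disks store
$$y=Au+PGh,\qquad\text{where } h=Qu. \tag{3}$$
The *hinted MDS code* is the code $\mathcal C^+$ of Section IV-C with this hint $h$.

**Theorem 5.** *The code $\mathcal C^+$ is MDS.*

*Proof.* By Theorems 2 and 3, it suffices to show that $(P,Q)$ covers $A$. Fix $S,T$ with $|S|=|T|$. Call a group *good* if it is regular and balanced for both $S$ and $T$. By (2), at most $\theta n$ groups are not good. In a good group, $|S_g-T_g|\le2\varepsilon m$.

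Suppose $u$ is supported on $S$, $Au$ vanishes on $T$, and $Qu=0$. In a good group, encode $(u_g,0)$ with the short code. The input is supported on $S_g$ blocks. The output $(A_gu_g,Q_gu_g)$ vanishes on at least
$$T_g+(r_0-r_g)\ge T_g+2\varepsilon m\ge S_g$$
blocks. Every square block sub-matrix of the short code is non-singular, so $u_g=0$. Thus $u$ is supported on at most $\theta n$ groups. Since $Cu=0$, (C2) gives $u=0$.

Now suppose $v$ is supported on $T$, $v^{\mathsf T}A$ vanishes on $S$, and $v^{\mathsf T}P=0$. The last condition says that $v_g^{\mathsf T}P_g=0$ for all $g$, and that $Cv=0$. In a good group, $v_g$ is supported on $T_g$ blocks, while $v_g^{\mathsf T}[A_g\ \ P_g]$ vanishes on at least $S_g+(k_0-k_g)\ge T_g$ blocks. Hence $v_g=0$, and (C2) gives $v=0$. ∎

## VI. Achieving Linear Time with Hinted MDS Codes

### A. Encoding and Recovery Complexity

**Theorem 6.** *If the short code is $c$-efficient, then $\mathcal C^+$ is $O(c+\rho^{-2})$-efficient. If the short code has $a$ rows over a field of degree $q$, then $\mathcal C^+$ has $a\log^{O(1)}n$ rows over a field of degree at most $q(na)^3\log^{O(1)}n$.*

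*Proof.* Since $\kappa\ge\rho^2n/4$, we have $na^+\le4D/\rho^2+n$. The claims on the number of rows and the field degree follow.

Let $q'$ be the degree of $K'$, and let $W=nmaq'$ be the number of bits in a codeword of $\mathcal C$. As $\varepsilon\log^\gamma n=1$ and $m\ge\log^\gamma n$,
$$Dq'\log^\gamma n=O(W),\qquad na^+q'\log^\gamma n=O(\rho^{-2}W). \tag{4}$$
Running one circuit of the short code in every group costs at most $n\cdot cn_0aq'\le2cW$ XORs.

*Encoding.* One run of the short encoder in each regular group gives $A_gu_g$ and $Q_gu_g$. By (C1), $Cu$ costs $O(W)$ XORs. We now have $h$.

The factors $Y$ and $\lambda$ of $G$ cost $O(1)$ XORs per bit. The factor $\Gamma$ costs $O(W)$ by Fact 4 and (4). Applying $P$ takes a second run of the short encoder in each regular group and one application of $C^{\mathsf T}$. Finally, the extra rows cost $O(\rho^{-2}W)$ by Theorem 3 and (4). This proves (P1).

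*Known failed disks.* Let $|E|\le t$. By Theorem 3, compute $h$ and the new data from the extra rows. Compute $PGh$ and subtract it from the surviving parity slots. By (3), each regular group now holds the short codeword with data $(u_g,0)$, except for $E_g$ erased blocks. Indeed, the data blocks that are not stored are zero, and the parity blocks $Q_gu_g$ that are not stored are part of $h$.

Call $g$ *usable* if it is regular and balanced for $E$. In a usable group,
$$E_g\le \frac{rm}{2n}+\varepsilon m\le\frac{r_0}{2}. \tag{5}$$
So (P2) for the short code recovers $u_g$. By (2), at most $\theta n$ groups are not usable.

Let $\hat u$ equal $u$ in the usable groups and zero elsewhere. Then $u-\hat u$ is supported on a known set of at most $\theta n$ groups. Also $C(u-\hat u)$ is known, because $Cu$ is part of $h$. By (C3), we recover $u$. The total cost is $O((c+\rho^{-2})W)$, which proves (P2).

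*Unknown failed disks.* Let $E$ be the unknown set of at most $t$ erroneous disks. Compute the list of Theorem 3, and do the following for each candidate hint.

1. Subtract $PGh$ from the received parity slots.
2. Run the error decoder of the short code in every regular group, filling in the blocks that are not stored as above. Let $\hat u$ be the result, with $\hat u_g=0$ where the decoder fails or the group is not regular.
3. Apply (C2) to $Cu-C\hat u$, separately in each bit position, taking $Cu$ from the candidate hint. Add the result to $\hat u$.
4. Encode this data, together with the new data of the candidate. Accept if the codeword differs from the received word on at most $t$ disks.

A candidate is dropped if step 3 fails, and each subroutine is stopped if it exceeds its time bound.

For the correct candidate, (5) shows that step 2 is correct in every usable group. Thus $u-\hat u$ is supported on at most $\theta n$ groups, step 3 returns $u$, and step 4 accepts. No other codeword can be accepted, since the distance is $r+1$ by Theorem 5.

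All these steps, and the generation of all the circuits, take polynomial time. This proves (P3). ∎

### B. The Main Result

**Theorem 7.** *Fix $\rho>0$. For all $n$ and $1\le k\le(1-\rho)n$, there is an explicit systematic binary $(n,k)$ MDS array code with strip size $\ell=n^{O(1)}$ such that encoding, and correcting any $\lfloor(n-k)/2\rfloor$ erroneous disks, take deterministic time $O(n\ell)$. The implied constants depend only on $\rho$, and the time includes constructing the code.*

*Proof.* For bounded $n$, use Theorems 4 and 1. For large $n$, apply the recursive step twice.

The code of length $n$ needs a short code of length $n_1$, where $\log n\le n_1\le\log^{O(1)}n$, whose fraction of parity disks is at least $\rho/2$. This code in turn needs a short code of length $n_2=(\log\log n)^{O(1)}$.

Theorem 4 supplies the code of length $n_2$, with one row and field degree $2^{O(n_2)}=n^{o(1)}$. By Theorems 5 and 6, the code of length $n_1$ is $O(\rho^{-2})$-efficient, with $(\log\log n)^{O(1)}\le n$ rows and field degree $n^{o(1)}$.

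A second application gives an $O(\rho^{-2})$-efficient code of length $n$ with strip size at most $n^{3+o(1)}$. Theorem 1 completes the proof. ∎

The distance and the decoding radius are exactly optimal. The time is optimal up to a constant factor, since a codeword has $n\ell$ bits.

## VII. Discussions

### A. Strip Size

The price of exactness is a long strip. The near-MDS codes of [7], [8] have symbols of constant size, while ours have $n^{O(1)}$ bits. We have not optimized this exponent or the constant in the running time, and we make no claim of practicality.

The polynomial bound is nevertheless the substance of the result. With exponential strips, Theorems 1 and 4 already suffice, because exhaustive search can be amortized. Whether linear time is possible for MDS codes with polylogarithmic strips remains open.

### B. Rate and Failure Model

An extra row carries about $r^2/4n$ hint symbols, which is why our constant depends on $\rho$. The construction does not give a uniform constant as the rate tends to 1.

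Theorem 7 concerns errors. We do not give a linear-time decoder for every mixture of errors and erasures that the distance allows. We also do not optimize rebuilding I/O, which is the goal of [1].

## VIII. Conclusion

We studied whether error correction in linear time requires a gap to the Singleton bound. For rates bounded away from 1 and symbols of polynomial length, it does not. Hinted MDS codes consist of diagonal copies of a short code and a low-rank coupling term. The intermediate result that determines this term is also carried by a few Reed–Solomon rows, at no cost in distance. The decoder obtains it by list decoding and then decodes the short codes separately.

## Appendix: Proof of Theorem 4

**The code.** Take the graph of Fact 1, without parallel edges. Delete all but $k$ inputs, and designate $r$ of the outputs. Number the edges $e=1,\dots,M$, where $M=O(n)$. Give edge $e$ the weight $w_e=2^e$, and put $\Delta=2^{M+1}$.

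Input $i$ carries a polynomial $z_i=u_i\in\mathbb F_2[x]$. Every other vertex $v$ carries
$$z_v=\sum_{e=(v',v)}x^{w_e}z_{v'}. \tag{6}$$
The designated outputs carry $A(x)u$, where the entries of $A(x)$ have degree less than $\Delta$.

Let $K$ be the first field of the tower whose degree $q$ is at least $\max(n\Delta^2,2^n)$. Let $\xi$ be its generator and $f$ its defining trinomial. The code has generator matrix $A(\xi)$. Evaluating (6) and reducing modulo $f$ costs $O(nq)$ XORs, which proves (P1).

**The MDS property.** Fix $S,T$ with $|S|=|T|$, and set the inputs outside $S$ to zero. Regard the values on $T$ as known. Then (6) is a square system $Bz=b$. It has one equation for each non-input vertex, and one unknown for each vertex in $S$ and each non-input vertex outside $T$. Each nonzero entry of $B$ is either a 1, pairing a vertex with itself, or the monomial $x^{w_e}$ of an edge.

The nonzero entries contain a perfect matching. To see this, take disjoint paths from $S$ to $T$. For each edge $(v',v)$ of a path, match equation $v$ with unknown $v'$. Match every remaining non-input vertex with itself.

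A perfect matching is determined by the set of edges it uses, and distinct sets have distinct weights. So $\det B\ne0$. If $A(x)|_{T,S}\,u=0$, then $b=0$ and hence $u=0$. Thus $\det A(x)|_{T,S}$ is a nonzero polynomial. Its degree is less than $n\Delta\le q$, so it does not vanish at $\xi$. The code is MDS.

**Inverting the unreduced product.** Move the matching of minimum weight to the diagonal, and divide each equation by its diagonal entry. The system becomes
$$z_i=b_i'+\sum_{j}x^{\omega_{ij}}z_j,\qquad|\omega_{ij}|\le\Delta,$$
with $O(n)$ terms in total. Draw an arc from $j$ to $i$ of length $\omega_{ij}$ for each term. Every directed cycle has positive length, since otherwise it would give a second matching of no greater weight.

Let $\pi_i$ be the least length of a path ending at $i$, the empty path included. Then $-O(n\Delta)\le\pi_i\le0$ and $\pi_i\le\pi_j+\omega_{ij}$. The polynomials $z_i'=x^{-\pi_i}z_i$ satisfy
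$$z_i'=x^{-\pi_i}b_i'+\sum_jx^{\omega_{ij}+\pi_j-\pi_i}z_j'.$$
All exponents in the sum are nonnegative. The arcs with exponent zero form an acyclic graph, because cycle lengths are unchanged.

We can therefore compute the coefficients of the $z'_i$ by increasing degree, and in topological order within each degree. Each degree costs $O(n)$ XORs. If $\deg u<q$, there are $q+O(n\Delta)=O(q)$ degrees.

Write $Z=A(x)|_{T,S}$. We have obtained an $\mathbb F_2$-linear map $\Lambda$, from vectors of degree less than $q+\Delta$ to vectors of degree less than $q$. It costs $O(nq)$ XORs and satisfies $\Lambda(Zu)=u$ whenever $\deg u<q$.

**Inverting the reduced product.** The disks store $\bar y=Zu\bmod f$. Thus $Zu=\bar y+f\varphi$, where $\deg\varphi<\Delta$, so that $\varphi$ has at most $n\Delta$ bits. Define
$$R(y)=y+Z\Lambda(y).$$
This linear map costs $O(nq)$ XORs, and it vanishes exactly on the vectors $Zu'$ with $\deg u'<q$. Hence $R(\bar y)=R(f\varphi)$.

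The map $\varphi\mapsto R(f\varphi)$ is injective. Indeed, if $f\varphi=Zu'$ with $\deg u'<q$, then $u'=0$ by the MDS property, and so $\varphi=0$.

Consequently $\varphi$ is a fixed linear function of at most $n\Delta$ bits of $R(\bar y)$. Computing it costs at most $(n\Delta)^2\le nq$ XORs. Finally $u=\Lambda(\bar y+f\varphi)$. So $A(\xi)|_{T,S}$ can be inverted with $O(nq)$ XORs.

**Recovery.** Given erased disks $E$ with $|E|\le t$, let $S$ be the erased data disks, and let $T$ be any $|S|$ surviving parity disks. One run of the encoder removes the contribution of the surviving data, and the inverse above recovers the rest. This proves (P2).

All these circuits are found by shortest-path computations, matching and linear algebra in time polynomial in $q$. To correct errors, try each of the at most $2^n\le q$ sets $E$ of size $t$, and accept a codeword that agrees with the received word outside $E$. Such a codeword exists, and it is unique because the distance is $r+1$. This proves (P3). ∎
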